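# The Goldberg conjecture for Kähler–Einstein metrics in dimensions four and six, and rigidity of complex Riemannian foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost Kähler structure compatible with a Kähler–Einstein metric on a compact manifold of real dimension four or six is Kähler. We also prove that a compact Kähler surface with constant Ricci eigenvalues is Einstein or locally symmetric, which answers a question of Apostolov, Drăghici and Moroianu. In all dimensions, we show that a Riemannian foliation with complex leaves on a compact Kähler–Einstein manifold is totally geodesic. The proofs rest on algebraicity theorems for non-holomorphic Monge–Ampère foliations.

## 1. Introduction

All manifolds are connected. "Analytic" means real-analytic, unless we write "complex analytic".

### Previous results

An *almost Kähler structure* on $(X,g)$ is an orthogonal almost complex structure whose fundamental form is closed. Goldberg [Go] conjectured that such a structure is Kähler when $g$ is Einstein and $X$ is compact. Sekigawa [Se] proved this for nonnegative scalar curvature. For negative scalar curvature it has remained open even when $g$ is a Kähler–Einstein metric on a complex surface.

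Apostolov, Drăghici and Moroianu [ADM] related that case to Kähler metrics with two distinct constant Ricci eigenvalues. They proved that compact examples are locally products if both eigenvalues are nonnegative. For surfaces they reached the same conclusion unless both eigenvalues are negative and the surface is of general type with positive even signature. They left open whether this alternative occurs, and noted that it would disprove Goldberg's conjecture. Derdzinski and Park [DP] quote the same alternative in 2026, and show that the underlying almost-product structures are abundant locally.

Riemannian foliations lead to the same structures. Nagy [N2] proved that a Riemannian foliation with complex leaves on a compact Kähler manifold is locally the product of a totally geodesic foliation and a *polar* one, meaning one with integrable orthogonal complement. The totally geodesic ones are classified in [N1]. The polar factor was left undetermined. Murphy and Nagy [MN] treated Hermitian symmetric spaces, and in noncompact type they reduced the problem to the polar case.

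### New results

**Theorem 1.** Let $g$ be a Kähler–Einstein metric on a compact manifold of real dimension $4$ or $6$. Every almost Kähler structure compatible with $g$, of either orientation, is Kähler.

**Theorem 2.** Let $X$ be a compact Kähler manifold whose Ricci tensor has exactly two eigenvalues, both constant. Then $X$ is locally a product of two Kähler–Einstein manifolds in each of the following cases:

1. $\dim_{\mathbb C}X=2$;
2. both eigenvalues are negative and one has complex multiplicity one.

The multiplicity condition is automatic for threefolds.

**Theorem 3.** Let $X$ be a compact Kähler manifold of any dimension. Suppose that the metric is Einstein, or that it is analytic and $X$ is of general type. Then every Riemannian foliation of $X$ with complex leaves is totally geodesic.

The classification in [N1] therefore covers all such foliations.

An *orthogonal pair* on a Kähler manifold is a smooth orthogonal splitting $TX=E\oplus F$ into nonzero complex subbundles, both integrable as real distributions. Neither is assumed holomorphic. Theorems 1–3 follow from the next result, which has no curvature hypothesis.

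**Theorem 4.** Let $(E,F)$ be an orthogonal pair on a compact Kähler manifold $X$ with analytic metric.

- (a) If $E$ or $F$ has complex rank one, then $E$ or $F$ is holomorphic.
- (b) If $X$ is of general type and $E$ or $F$ is holomorphic, then both are parallel.
- (c) If $\dim_{\mathbb C}X=2$, then both are parallel.

Kähler metrics of constant scalar curvature are analytic by elliptic regularity. So Theorems 1 and 2, and the Einstein case of Theorem 3, need no regularity assumption.

We do not prove Goldberg's conjecture for arbitrary Einstein metrics. We also leave open orthogonal pairs in which both summands are non-holomorphic and of rank at least two.

### Method

Following Semmes [Sm] and Donaldson [Do], we encode a Monge–Ampère foliation in a twisted cotangent bundle. This gives a germ of a complex submanifold in each cotangent space. If the foliation is not holomorphic, its conormal bundle has some positive curvature along the leaves. We use this to prove that the germs are algebraic, in the spirit of Bogomolov–McQuillan [BM] and Bost [Bo]. Their behaviour at infinity then produces global holomorphic tensors, which our hypotheses exclude.

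## 2. Preliminaries

In Sections 2–4, $(X,\omega)$ is a compact Kähler manifold of complex dimension $n$ with analytic metric.

### 2.1. Orthogonal pairs

For an orthogonal pair write $\omega=\alpha+\beta$, where $\ker\alpha=E$ and $\ker\beta=F$. In terms of the underlying real bundles, integrability gives
$$d\alpha\in\Lambda^3F^*\oplus(E^*\otimes\Lambda^2F^*),\qquad d\beta\in\Lambda^3E^*\oplus(F^*\otimes\Lambda^2E^*).$$
Since $d\alpha=-d\beta$, both forms are closed. Conversely, if they are closed, their kernels are integrable. The forms $\alpha,\beta$ have constant trace, so they are harmonic and hence analytic. The form $\beta-\alpha$ defines an almost Kähler structure.

The second fundamental form of a complex submanifold has no $(1,1)$ part. Moreover,
$$g(\nabla_{\bar e}f,\bar e')=-g(f,\nabla_{\bar e}\bar e')$$
for $(1,0)$ fields $e,e'$ in $E$ and $f$ in $F$. Hence $F$ is holomorphic exactly when $E$ is totally geodesic, that is, when the foliation $F$ is Riemannian. If both summands are holomorphic, both are parallel.

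### 2.2. The twist

Let $\alpha$ be any analytic closed semipositive $(1,1)$-form of constant rank $q$, with $0<q<n$. Its kernel $E$ defines a foliation with complex leaves of dimension $p=n-q$. The bundles $E$ and $N=TX/E$ are holomorphic along the leaves, and $\alpha$ is a Hermitian metric on $N$.

Choose holomorphic coordinates $x=(t^a,z^i)$, with $a\le p$ and $i\le q$, such that $\alpha=i\partial\bar\partial\varphi$ and $h_{i\bar j}=\varphi_{i\bar j}$ is invertible. Then $E$ is spanned by the fields $V_a=\partial_a+v_a^i\partial_i$ determined by
$$\varphi_{a\bar J}+v_a^i\varphi_{i\bar J}=0\quad\text{for every coordinate index }J.\tag{1}$$
By integrability the fields $V_a,\bar V_b$ commute, so $\bar V_bv_a^i=0$.

Glue the cotangent bundles of the charts using translation by the holomorphic forms $\partial(\varphi'-\varphi)$. This gives a holomorphic affine bundle $W\to X$ modelled on $T^*X$, with fibre coordinates $(\xi_a,\xi_i)$. The forms $\partial\varphi$ define a global analytic section $\Gamma$ of $W$. By the conjugate of (1), **$\Gamma$ is holomorphic along the leaves**.

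Complexify $\varphi$. The holomorphic map $(x,\bar y)\mapsto(x,\partial\varphi(x,\bar y))$ has constant rank $n+q$ near the diagonal. Its image is locally a graph
$$\xi_a=H_a(x,\xi_i),\qquad H_a\text{ holomorphic}.\tag{2}$$
A holomorphic function on this graph that vanishes along $\Gamma$ vanishes identically, because its pullback vanishes for $y=x$. The graphs therefore glue to a complex submanifold $\Sigma$ of a neighbourhood of $\Gamma(X)$. We shrink $\Sigma$ so that the fibres $\Lambda_x$ of the submersion $\Sigma\to X$ are connected.

Differentiate $\varphi_a=H_a(x,\varphi_i)$ in antiholomorphic directions and compare with (1). This gives $v_a^i=-\partial H_a/\partial\xi_i$ along $\Gamma$. Consequently
$$T_{\Gamma(x)}\Lambda_x=N_x^*,\qquad \partial_{\bar l}v_a^k=G_a^{kj}h_{j\bar l},\qquad G_a^{kj}:=-\frac{\partial^2H_a}{\partial\xi_k\partial\xi_j}\circ\Gamma.\tag{3}$$
The tensor $G\in E^*\otimes S^2N$ is the *twist* of Bedford and Burns [BB]. It is analytic and leafwise holomorphic. It vanishes identically exactly when $E$ is holomorphic.

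For a Hermitian bundle $\mathcal V$ that is holomorphic along the leaves, let $\nabla$ be the leafwise Chern connection and $\Theta$ its curvature. Put $K^{\mathcal V}=\sum_a\Theta(e_a,\bar e_a)$, where $(e_a)$ is a unitary frame of $E$.

Differentiating (1) gives $V_ah_{i\bar j}=-(\partial_iv_a^k)h_{k\bar j}$. Thus $\Theta^N(V_a,\bar V_b)$ has matrix
$$\bar V_b\,\partial_iv_a^k=-(\partial_i\bar v_b^{\,l})(\partial_{\bar l}v_a^k).$$
Viewing $G(e_a)$ as a map $N^*\to N$, we obtain the Bedford–Burns formula
$$K^N=-R,\qquad R:=\sum_aG(e_a)G(e_a)^*\ge0,\qquad \operatorname{tr}R=|G|^2.\tag{4}$$

### 2.3. Two integral lemmas

Integrals are taken against the volume form $\alpha^q\wedge\omega^p$. In a foliation box this is the product of a transverse measure and the volume form of the leaves. By a partition of unity and Fubini's theorem, we can integrate by parts along the leaves, even for functions that are only measurable transversally. Write $\Delta_Ef=\sum_a\partial\bar\partial f(e_a,\bar e_a)$.

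**Lemma 5.** Let $s$ be a bounded, measurable, leafwise holomorphic section of $\mathcal V$ that is nonzero almost everywhere. Put $\hat s=s/|s|$ and $\tau=(\nabla s)^\perp/|s|$, where $\perp$ denotes the component orthogonal to $s$. Then
$$0\le\int|\tau|^2\le\int\langle K^{\mathcal V}\hat s,\hat s\rangle .$$

*Proof.* Leafwise derivatives of $s$ are bounded by Cauchy's estimates. The Bochner formula gives
$$\Delta_E\log(|s|^2+\varepsilon)\ge\frac{|(\nabla s)^\perp|^2-\langle K^{\mathcal V}s,s\rangle}{|s|^2+\varepsilon}.$$
The left side has integral zero. Let $\varepsilon\to0$. ∎

**Lemma 6.** Suppose $G\not\equiv0$, and let $S\subsetneq X$ be a closed complex analytic subset. No smooth function $u$ on $X\setminus S$ is bounded above and satisfies $\Delta_Eu\ge|G|^2$.

*Proof.* There is a function $\psi$, smooth off $S$ and tending to $-\infty$ along $S$, with $i\partial\bar\partial\psi\ge-C\omega$ [DPa, Lemma 2.1]. Let $\chi$ be smooth and convex, constant on $(-\infty,0]$, with $\chi'=1$ on $[1,\infty)$. For $\varepsilon>0$, the function $\chi(u+\varepsilon\psi+j)$ extends smoothly to $X$. Hence
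$$0=\int\Delta_E\,\chi(u+\varepsilon\psi+j)\ge\int\chi'(u+\varepsilon\psi+j)\,(|G|^2-pC\varepsilon).$$
Letting $j\to\infty$ and then $\varepsilon\to0$ gives $G\equiv0$. ∎

## 3. Forms of rank one

The next theorem does not require a complementary foliation.

**Theorem 7.** Let $\alpha$ be an analytic closed semipositive $(1,1)$-form of constant rank one on $X$ whose kernel is not holomorphic. Then there are a holomorphic line bundle $M$ smoothly isomorphic to $N^*$, an integer $d\ge2$, and a nonzero holomorphic map
$$M^{\otimes d}\longrightarrow\Omega_X^1.$$

*Proof.* Here the $\Lambda_x$ are curves, $K^N=-|G|^2$, and $G\not\equiv0$.

**Step 1: the curves are algebraic of bounded degree.** Let $\mathcal P_m$ be the holomorphic bundle of polynomials of degree at most $m$ on the fibres of $W$. Since $\mathcal P_m=S^m\mathcal P_1$, it has a metric whose curvature is bounded by $Cm$, with $C$ independent of $m$.

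Let $r=r(m)$ be the maximum over $x$ of the dimension of the restriction of $\mathcal P_{m,x}$ to $\Lambda_x$. For a local fibre coordinate $\zeta$ on $\Sigma$, consider the Wronskian
$$f_1\wedge\dots\wedge f_r\longmapsto\det(\partial_\zeta^{\,j-1}f_i)\,(d\zeta)^{r(r-1)/2}.$$
It is independent of the choice of $\zeta$, holomorphic on $\Sigma$, and not identically zero. Its pullback by $\Gamma$ is therefore a nonzero, analytic, leafwise holomorphic section of $\Lambda^r\mathcal P_m^*\otimes N^{r(r-1)/2}$. Lemma 5 gives
$$\frac{r(r-1)}2\int|G|^2\le C'rm.$$
Thus $r(m)\le1+\delta m$ for an integer $\delta$ independent of $m$. This bounds the Hilbert function of the Zariski closure $C_x$ of $\Lambda_x$ in $W_x$. So $C_x$ is an irreducible curve of degree at most $\delta$.

**Step 2: they form a holomorphic family.** Let $\mathcal I\subset\mathcal P_\delta$ be the sheaf of polynomials vanishing on $\Sigma$. Taylor expansion in $\zeta$ describes $\mathcal I$ by linear equations with holomorphic coefficients. Locally, a maximal generically independent set of these equations suffices, so $\mathcal I$ is coherent. Off a proper complex analytic subset, its fibre consists of all polynomials of degree at most $\delta$ vanishing on $C_x$. Their homogenizations cut out the projective closure $\bar C_x$ as a set.

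In the projective completion of $W$, take the irreducible component of the zero locus of $\mathcal I$ that contains $\Sigma$. Let $\mathcal C$ be its normalization. It has dimension $n+1$, so $\Sigma$ lifts to an open subset of $\mathcal C$.

The singular locus of $\mathcal C$ has codimension at least two and cannot dominate $X$. By generic smoothness, there is a proper complex analytic subset $S$ such that, over $X^\circ=X\setminus S$:

- $\mathcal C\to X$ is a proper submersion whose fibre $\mathcal C_x$ is the normalization of $\bar C_x$;
- the reduced preimage $D$ of the hyperplane at infinity is an unramified cover.

We have $\Lambda_x\subset\mathcal C_x\setminus D_x$. By compactness of $X$, there is $\varepsilon>0$ such that every $x$ admits an injective holomorphic map from the unit disc
$$j_x:\mathbb D\to\Lambda_x,\qquad j_x(0)=\Gamma(x),\qquad |j_x'(0)|\ge\varepsilon.\tag{5}$$

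**Step 3: $\mathcal C_x$ has genus zero.** Suppose not. Let $\mathcal H\to X^\circ$ be the bundle with fibres $H^0(\mathcal C_x,\Omega^1)$ and the $L^2$ metric. Its curvature is Griffiths semipositive [Gr].

Evaluation at $\Gamma(x)$ is a leafwise holomorphic section $\mathrm{ev}$ of $\mathcal H^*\otimes N$. It has no zeros, since the canonical system of a curve of positive genus has no base points. Hence
$$\Delta_E\log|\mathrm{ev}|^2\ge|G|^2.$$
The mean value inequality on the discs (5) bounds $|\mathrm{ev}|$ uniformly. This contradicts Lemma 6.

**Step 4: $D_x$ is a single point.** It is nonempty. Suppose it has at least two points. For distinct $a,b\in D_x$, let $f_{ab}$ be a rational function on $\mathcal C_x\cong\mathbb P^1$ with divisor $a-b$. The form $df_{ab}/f_{ab}$ does not depend on this choice.

Multiply these forms over all ordered pairs $(a,b)$ and evaluate at $\Gamma(x)$. The result is a nowhere zero, leafwise holomorphic section $\eta$ of $N^\ell$ over $X^\circ$, with $\ell\ge2$. It satisfies $\Delta_E\log|\eta|^2=\ell|G|^2$.

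Each function $f=f_{ab}\circ j_x$ is univalent and omits $0$. Koebe's quarter theorem gives $|f'(0)/f(0)|\le4$. Hence $|\eta|\le(4/\varepsilon)^\ell$, again contradicting Lemma 6.

**Step 5: the affine structure extends over $S$.** We now know that $\mathcal C_x\setminus D_x\cong\mathbb C$ for $x\in X^\circ$. Near any point of $X$, choose a chart $(x,\zeta)\in O\times\mathbb D$ of $\Sigma$ containing $\Gamma(O)$. For $x\in O\setminus S$, let $s(x,\cdot)$ be the affine coordinate on $\mathcal C_x\setminus D_x$ normalized by
$$s(x,0)=0,\qquad\partial_\zeta s(x,0)=1.$$
The function $s$ is holomorphic in $(x,\zeta)$, because over $X^\circ$ the family $\mathcal C$ is a $\mathbb P^1$-bundle with section $D$. It is univalent in $\zeta$, so Koebe's estimates give
$$|s|\le\frac{|\zeta|}{(1-|\zeta|)^2},\qquad|\partial_\zeta s|\ge\frac{1-|\zeta|}{(1+|\zeta|)^3}.$$
By Riemann's extension theorem, $s$ extends holomorphically to $O\times\mathbb D$, and $\partial_\zeta s$ has no zeros there.

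For two such charts, the vertical fields $\partial/\partial s$ differ near $\Gamma$ by a nowhere zero holomorphic function of $x$ alone. This holds over $X^\circ$, hence everywhere by continuity. These fields are therefore local frames of a holomorphic line bundle $M$ on $X$. Evaluation along $\Gamma$ identifies $M$ smoothly with $N^*$.

The inclusion $\iota:\Sigma\to W$ is polynomial in $s$ of degree at most $\delta$ over $X^\circ$, hence everywhere. Let $d$ be its maximal degree. Then $\partial_s^d\iota$ depends only on $x$ and defines a nonzero holomorphic map $M^d\to\Omega^1_X$. If $d=1$, all the $\Lambda_x$ are straight, and $G\equiv0$ by (3). So $d\ge2$. ∎

The following proposition proves Theorem 4(a).

**Proposition 8.** Let $(E,F)$ be an orthogonal pair with $F$ of rank one and $E$ not holomorphic. Then $F$ is holomorphic, and
$$k:=c_1(F^*)\cdot[\beta]^{n-1}\le0.$$

*Proof.* Theorem 7 gives a nonzero $\sigma:M^d\to\Omega_X^1$, with $d\ge2$ and $c_1(M)=c_1(F^*)$.

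Now apply Section 2 to $\beta$. Its leaves are the curves tangent to $F$. Denote its normal bundle by $N'$, its twist by $G'$, and the operator in (4) by $R'$. For a line bundle $L$ holomorphic along these leaves, Chern–Weil theory shows that $\int K^L$ is a fixed positive multiple of $c_1(L)\cdot[\beta]^{n-1}$.

If $\sigma|_F\not\equiv0$, apply Lemma 5 to this analytic section of $M^{-d}\otimes F^*$. We get $(1-d)k\ge0$.

Otherwise $\sigma$ is a section of $M^{-d}\otimes N'^*$. Apply $\bar\partial$ to $\sigma(V)=0$ for $V$ in $F$. Since $\sigma$ is holomorphic, (3) shows that $\sigma$ annihilates the image of $G'$. By (4), $\langle K^{N'^*}\sigma,\sigma\rangle=0$, and Lemma 5 gives $-dk\ge0$.

In both cases $k\le0$.

Suppose $G'\not\equiv0$. Applying Lemma 5 to $G'\in F^*\otimes S^2N'$ gives
$$\int K^{F^*}\ge\int\frac{2\operatorname{tr}(R'^2)}{|G'|^2}>0.$$
This contradicts $k\le0$. Hence $F$ is holomorphic. ∎

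## 4. Pairs with a holomorphic summand

Here $(E,F)$ is an orthogonal pair of arbitrary ranks with $F$ holomorphic. Let $\mathcal N\subset\Omega_X^1$ be the conormal bundle of $F$. "Leaf" always means a leaf of $E$.

**Theorem 9.** If $E$ is not holomorphic, then at least one of the following holds:

1. $H^0(X,\mathcal N\otimes S^dF)\ne0$ for some $d\ge2$;
2. $H^0(X,L\otimes S^mF)\ne0$ for some $m\ge1$ and some holomorphic line bundle $L$ with $c_1(L)=0$.

Choose the coordinates $t^a$ to be first integrals of $F$. Along the leaves we identify $N$ with $F$ and $E^*$ with $\mathcal N$.

The quotient $W_F=W/\mathcal N$ is a holomorphic affine bundle modelled on $F^*$. By (2), $\Sigma$ is the graph of a holomorphic section $H$ of $W\to W_F$, defined near the image of $\Gamma$. For $j\ge2$ its fibre derivative $D^jH$ is a tensor. Thus
$$T_j:=(D^jH)\circ\Gamma$$
is an analytic, leafwise holomorphic section of $\mathcal N\otimes S^jF$, and $T_2=-G$.

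### 4.1. Removing the flat directions

We use a leafwise analogue of Fujita's decomposition of a Hodge bundle [Fu]. Let $\mathcal M$ be the smallest $C^\infty(X)$-module of sections of $F$ that contains $R\sigma$ for every smooth section $\sigma$ and is stable under $\nabla_Y$ for every real vector field $Y$ tangent to $E$. Put
$$P_x=\{v(x):v\in\mathcal M\},\qquad U_x=P_x^\perp\subset F_x.$$
Equivalently, $P_x$ is spanned by the images of the leafwise derivatives $(\nabla^jR)_x$, $j\ge0$.

The measurable splitting $F=P\oplus U$ is parallel along each leaf. Indeed, let $u$ be parallel along an analytic path in a leaf, with $u(0)\in U$. Pair $u$ with $\nabla^jR$ evaluated on parallel fields. The resulting analytic function has zero Taylor series at $0$, so $u$ remains in $U$.

Let $r$ be the maximal rank of $P$. For large $l$, the analytic endomorphism
$$B=\sum_{j\le l}(\nabla^jR)(\nabla^jR)^*$$
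has rank $r$ and image $P$ on an open set $X'$ of full measure. In particular, finitely many elements of $\mathcal M$ span $P$ over $X'$.

Let $e_r(B)$ be the $r$th elementary symmetric function of the eigenvalues of $B$. By Cayley–Hamilton, on $X'$ the product of $e_r(B)$ with the projector onto $P$ is a polynomial in $B$ with globally analytic coefficients.

Let $T_{k,l}$ be the component of $T_{k+l}$ in $\mathcal N\otimes S^kP\otimes S^lU$. It is bounded and leafwise holomorphic. After multiplication by a power of $e_r(B)$, it agrees on $X'$ with a global analytic section. So it either vanishes on $X'$ or is nonzero almost everywhere.

**Lemma 10.** There is $k_0$ such that $T_{k,l}=0$ on $X'$ for all $k>k_0$ and all $l$.

*Proof.* Suppose there is a sequence of nonzero sections $s=T_{k,l}$ with $k\to\infty$. Constants below do not depend on $k$ or $l$.

Rescale the metric on each $S^jF$ so that multiplication $c_v$ by a vector $v$ has as its adjoint the contraction derivation $\iota_v$. Then $[\iota_w,c_v]=\langle v,w\rangle$. For $w\in P$, the operator $\iota_w$ has norm at most $\sqrt k\,|w|$ on tensors of degree $k$ in $P$.

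Put $\nu(v)=|\iota_v\hat s|^2$. Let $(f_i)$ be a unitary eigenbasis of $R|_P$, with eigenvalues $\lambda_i\ge0$. Then $\sum_i\nu(f_i)=k$. Since $R$ vanishes on $U$, it acts on symmetric tensors as $\sum_i\lambda_ic_{f_i}\iota_{f_i}$. Lemma 5 therefore gives
$$\int|\tau|^2+\int\sum_i\lambda_i\,\nu(f_i)\le C.\tag{6}$$
By Cauchy–Schwarz, $\int\nu(R\sigma)=O(1)$ for each fixed $\sigma$.

We claim that for fixed $v\in\mathcal M$ and $w=\nabla_Yv$,
$$\int\nu(w)\le C_{v,Y}\sqrt k\,\Big(1+\int\nu(v)\Big)^{1/2}.\tag{7}$$
Set $\rho=\langle\iota_v\hat s,\iota_w\hat s\rangle$. Where $s\ne0$,
$$Y\rho=\nu(w)+\langle\iota_v\hat s,\iota_{\nabla_Yw}\hat s\rangle+\langle\iota_v\hat s,\iota_w\tau_Y\rangle+\langle\iota_v\tau_Y,\iota_w\hat s\rangle.$$
The function $\rho$, and the second and third terms, are bounded in absolute value by $C\sqrt{k\,\nu(v)}\,(1+|\tau|)$. Since $\tau_Y\perp\hat s$, the last term equals $\langle\tau_Y,\iota_wc_v\hat s\rangle$. As $|c_v\hat s|^2=\nu(v)+|v|^2$, it is bounded by $C\sqrt{k(1+\nu(v))}\,|\tau|$.

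On almost every plaque, $\rho$ is bounded, is smooth off a proper complex analytic subset, and has square-integrable derivative by (6). Hence it lies in $W^{1,2}$ there, and
$$\int Y\rho=-\int\rho\,\operatorname{div}_EY.$$
Cauchy–Schwarz and (6) now give (7).

The sections $v\in\mathcal M$ with $\int\nu(v)=o(k)$ form a submodule. It contains every $R\sigma$ and is stable under $\nabla_Y$ by (7), so it equals $\mathcal M$.

Choose finitely many $v_j\in\mathcal M$ spanning $P$ over $X'$. Let $\lambda(x)>0$ be the least eigenvalue of $\sum_jv_jv_j^*$ on $P_x$. Then $\sum_j\nu(v_j)\ge k\lambda$. Integrating gives $k\int\lambda=o(k)$, a contradiction. ∎

### 4.2. Rationality

**Lemma 11.** Let $H(u,w)$ be a $\mathbb C^p$-valued holomorphic germ at the origin of $\mathbb C^a\times\mathbb C^b$ that is polynomial of bounded degree in $u$. Suppose the common kernel of the Hessians of its components has constant dimension near $0$ and equals $0\times\mathbb C^b$ at $0$. Then $H$ is rational.

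*Proof.* The kernel distribution is tangent to the level sets of $dH$. We recall the classical proof that these are open subsets of affine subspaces. For kernel fields $Z,Z'$, differentiating $D^2H(Z,Z')=0$ gives $D^3H(Z,Z',\cdot)=0$. Differentiating $D^2H(Z,\cdot)=0$ along $Z'$ then shows that $D_{Z'}Z$ is again a kernel field.

Write the distribution as $du=A(u,w)\,dw$. By Cramer's rule, $A$ is a quotient of polynomials in $u$ with coefficients holomorphic in $w$, with denominator nonzero at the origin. Since the level sets are affine, the maps
$$\Phi_w(u)=u+A(u,0)w,\qquad\Psi_w(u)=u-A(u,w)w$$
are inverse to each other. Since $dH$ is constant on each level set,
$$H(\Phi_w(u),w)=H(u,0)+dH_{(u,0)}\big(A(u,0)w,\,w\big).\tag{8}$$

As a map in $u$, $\Phi$ is rational over the field $\mathbb C(w)$. It has the rational inverse $\Psi$ over the larger field of meromorphic germs in $w$. The degree of a rational self-map of affine space is unchanged by extension of the ground field. So $\Phi$ is birational over $\mathbb C(w)$, and $\Psi$ is rational in $(u,w)$. The right side of (8) is rational, hence so is $H$. ∎

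*Proof of Theorem 9.* Take $x\in X'$ at which $G:F^*\to\mathcal N\otimes F$ has its maximal rank. Almost every point has this property. Larger minors of $D^2H$ vanish along $\Gamma$, hence on $\Sigma$. So the Hessian of $H_x$ has constant rank near $\Gamma(x)$.

Its kernel at $\Gamma(x)$ contains the annihilator of $P_x$, since the image of each $G(e_a)$ lies in $P$. The kernel therefore has a complement inside the annihilator of $U_x$. By Lemma 10, $H_x$ is polynomial of degree at most $k_0$ in these complementary directions. Lemma 11 shows that $H_x$ is rational.

For $l>m\ge0$, let $Z_{m,l}$ be the set of $x$ for which some nonzero polynomial $Q$ of degree at most $m$ on $(W_F)_x$ makes every $QH_a(x,\cdot)$ a polynomial of degree at most $l$. This condition is independent of the charts. It is a linear system for $Q$ with coefficients holomorphic in $x$, so $Z_{m,l}$ is a closed complex analytic subset.

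One of these countably many sets has positive measure and so equals $X$. Choose such a pair $(m,l)$ with $m$ minimal. Call $x$ *general* if it lies in no $Z_{m',l'}$ with $m'<m$. General points are dense. At a general point, the solutions $Q$ are exactly the scalar multiples of the least common denominator of the $H_a(x,\cdot)$.

The sheaf of solutions is thus a saturated rank one subsheaf of a vector bundle. It is reflexive, hence a line bundle, which we call $L^{-1}$. The coefficients of a local generator $Q(x,\xi)$ have no common zero in codimension one.

We claim that $Q$ has no zeros in the domain of $H$. Otherwise its zero hypersurface contains a point $(x_1,\xi_1)$ of that domain with $Q(x_1,\cdot)\not\equiv0$. By Hurwitz's theorem, $Q(x,\cdot)$ then vanishes somewhere near $\xi_1$ for general $x$ near $x_1$. But a rational map cannot be holomorphic at a zero of its least common denominator.

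So $Q\circ\Gamma$ is a nowhere zero smooth section of $L$, and $c_1(L)=0$. If $m\ge1$, the leading form of $Q$ is a nonzero holomorphic section of $L\otimes S^mF$.

If $m=0$, then $H$ is fibrewise polynomial of some maximal degree $d$, and $d\ge2$ because $G\not\equiv0$. Then $D^dH$ is a nonzero holomorphic section of $\mathcal N\otimes S^dF$ on $X$. ∎

## 5. Proofs of the main theorems

### Theorem 4(b)

By Theorem 9 and §2.1, it suffices to show that on a manifold $X$ of general type
$$H^0(X,\Omega_X^1\otimes S^dTX)=0\quad(d\ge2),\qquad H^0(X,L\otimes S^mTX)=0\quad(m\ge1,\ c_1(L)=0).$$
This is a standard consequence of semistability.

The manifold $X$ is projective and has a canonical model $X_c$ [BCHM]. Outside a subset of codimension at least two, $X_c$ is isomorphic to an open subset of $X$. The tangent sheaf of a projective variety with canonical singularities and ample canonical class is semistable with respect to that class [Gu].

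By the restriction theorem [Fl], $TX$ is therefore semistable of slope $-\mu<0$ on general complete intersection curves of high degree in this open subset. On those curves, the two bundles above are semistable of slopes $(1-d)\mu$ and $-m\mu$. Both slopes are negative, so every section vanishes on the curves. The curves cover a dense subset of $X$. ∎

### Theorem 4(c)

By part (a), we may assume $F$ is holomorphic. Suppose $E$ is not. Put $\eta=c_1(F^*)$ and $\nu=c_1(\mathcal N)$ in $H^2(X,\mathbb R)$, so that
$$K_X=\eta+\nu,\qquad c_2(X)=\eta\cdot\nu.$$
Formula (4) gives $\eta\cdot[\alpha]>0$. Lemma 5, applied to $G\in\mathcal N\otimes F^2$, gives $\nu\cdot[\alpha]>0$. Proposition 8 gives $\eta\cdot[\beta]\le0$.

The form $\beta$ is locally pulled back from the leaf space of $F$, so the curvature of $\mathcal N$ is a function times $\beta$. Hence $\nu^2=\nu\cdot[\beta]=[\beta]^2=0$. By the Hodge index theorem $\nu=c[\beta]$, and $c>0$. We now use the classification of Kähler surfaces [BHPV].

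*Suppose $\kappa(X)\ge0$.* Then $\eta\cdot[\beta]=K_X\cdot[\beta]\ge0$. So this number is zero, and $c_2(X)=0$. Thus $X$ is minimal and not of general type. Since $K_X\cdot[\alpha]>0$, we have $\kappa(X)=1$.

Let $f:X\to C$ be the elliptic fibration. As $c_2(X)=0$, its only singular fibres are multiples $m_iF_i$ of smooth curves, and $\chi(\mathcal O_X)=0$. The class $K_X$ is a positive multiple of the fibre class, so $\beta$ vanishes on the fibres. The fibres are therefore tangent to $F$, and
$$\mathcal N=f^*K_C\otimes\mathcal O\Big(\sum_i(m_i-1)F_i\Big).$$
Kodaira's canonical bundle formula gives $\nu=K_X$. So $\eta=0$, a contradiction.

*Suppose $\kappa(X)=-\infty$.* Since $[\beta]\ne0$ and $[\beta]^2=0$, the surface is not $\mathbb P^2$. It therefore has a morphism to a curve with general fibre $\mathbb P^1$.

On the normalization of any rational curve, $\mathcal N$ has nonnegative degree, so it maps to $\Omega^1_{\mathbb P^1}$ by zero. Thus every rational curve is tangent to $F$. Distinct leaves are disjoint, so the ruling has no singular fibres.

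Hence $X$ is a $\mathbb P^1$-bundle with vertical bundle $F$. It follows that $b_2(X)=2$, $\eta^2=0$, and $\eta\cdot[\beta]<0$. The two isotropic lines of $H^2(X,\mathbb R)$ are spanned by $[\alpha]$ and $[\beta]$. So $\eta$ is a multiple of $[\alpha]$, contradicting $\eta\cdot[\alpha]>0$. ∎

### Theorem 2

Decompose $\omega=\alpha+\beta$ along the Ricci eigenspaces. The Ricci form is $\lambda\alpha+\lambda'\beta$ with constants $\lambda\ne\lambda'$. As observed in [ADM], it follows that $\alpha$ and $\beta$ are closed, so the eigenspaces form an orthogonal pair. The metric is analytic because its scalar curvature is constant.

Case 1 follows from Theorem 4(c). In case 2, $K_X$ is ample, and Theorem 4(a) and (b) apply. In both cases de Rham's theorem gives the local product. ∎

### Theorem 3

Let $\mathcal V$ be the tangent distribution of the foliation. Nagy's theorem [N2, Theorem 1.1 and the end of its proof] provides a parallel complex splitting $TX=D^0\oplus D^1$ with the following properties:

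- $\mathcal V=\mathcal V^0\oplus\mathcal V^1$, with $\mathcal V^i\subset D^i$;
- $\mathcal V^0$ is totally geodesic;
- $\mathcal V^1$ is Riemannian, with integrable orthogonal complement in $D^1$.

If $\mathcal V^1$ is $0$ or $TX$, there is nothing to prove. Otherwise $F=\mathcal V^1$ and $E=F^\perp$ form an orthogonal pair with $F$ holomorphic.

If the metric is analytic and $X$ is of general type, then $F$ is parallel by Theorem 4(b). This includes Einstein metrics of negative scalar curvature. For Einstein metrics of nonnegative scalar curvature, Sekigawa's theorem shows that $\beta-\alpha$ is parallel, so $F$ is parallel again. In each case $\mathcal V$ is totally geodesic. ∎

### Theorem 1

Let $(X,g,J)$ be Kähler–Einstein of complex dimension $n\in\{2,3\}$. By Sekigawa's theorem we may assume that the scalar curvature is negative, so $K_X$ is ample. Every orthogonal pair on $X$ has a summand of rank one, and is therefore parallel by Theorem 4(a) and (b).

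Let $J'$ be a compatible almost Kähler structure. Write $J'=Jh+B$, where $h$ is symmetric and commutes with $J$, while $B$ is skew and anticommutes with $J$. The equation $J'^2=-1$ becomes
$$h^2=1+B^2,\qquad hB=Bh.$$
The fundamental form of $J'$ is harmonic. Since $(X,g,J)$ is compact Kähler, its components by $J$-type are harmonic too. Thus $\theta=\omega(h\,\cdot,\cdot)$ is closed, $\operatorname{tr}h$ is constant, and $g(B\,\cdot,\cdot)=\operatorname{Re}\sigma$ for a holomorphic two-form $\sigma$.

If $\sigma\equiv0$, then $h^2=1$. Either $J'=\pm J$, or the closed forms $(\omega\pm\theta)/2$ define an orthogonal pair. In both cases $J'$ is parallel.

Suppose $\sigma\not\equiv0$. On the connected dense set where $\sigma\ne0$, the bundle $E=(\ker B)^\perp$ has complex rank two. If $v\in E$ is an eigenvector of $h$, then $Bv$ is an eigenvector with the same eigenvalue, orthogonal to $v$ and $Jv$. So $h|_E$ is a scalar $a$, with $|a|<1$. If $n=3$, then $h$ acts on the complex line $\ker B$ by a constant $\epsilon=\pm1$.

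Since $\operatorname{tr}h$ is constant, so is $a$. Hence $|\sigma|$ is a positive constant on all of $X$.

For $n=2$ this trivializes $K_X$, which is impossible.

For $n=3$, the closed form $(\omega-\epsilon\theta)/(1-\epsilon a)$ is the $E$-component of $\omega$. So $(E,\ker B)$ is an orthogonal pair, and it is parallel. Then $\sigma$ is a holomorphic section of $\det E^*$ of constant nonzero length. The local factor tangent to $E$ is therefore Ricci-flat, contradicting the negative Einstein constant. ∎

## 6. The hypotheses are needed

Compactness cannot be dropped from Theorem 1. The symmetric space $SO(2,3)/(SO(2)\times SO(3))$ carries a non-integrable almost Kähler structure [ADM].

For the other hypotheses, consider on $\mathbb H\times\mathbb C^2$ the classical Kähler form
$$\omega=i\partial\bar\partial\Big(-\log\operatorname{Im}t+\frac{(\operatorname{Im}z_1)^2+(\operatorname{Im}z_2)^2}{\operatorname{Im}t}\Big).$$
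It is invariant under $SL_2(\mathbb R)\ltimes(\mathbb R^2)^2$ and descends to the universal abelian surface over a compact Shimura curve. The distributions
$$F=\mathbb C\,\partial_{z_1},\qquad E=\ker\,i\partial\bar\partial\,\frac{(\operatorname{Im}z_1)^2}{\operatorname{Im}t}$$
descend to an orthogonal pair with $F$ holomorphic and $E$ not holomorphic. The curves $\Lambda_x$ of Section 3 are parabolas.

Thus Theorem 4(c) fails for threefolds, and "general type" cannot be omitted from Theorems 3 and 4(b). This metric has two constant Ricci eigenvalues, one negative and simple and the other zero, and its Ricci tensor is not parallel. So "negative" cannot be replaced by "nonpositive" in Theorem 2.

## References

[ADM] V. Apostolov, T. Drăghici, A. Moroianu, *A splitting theorem for Kähler manifolds whose Ricci tensors have constant eigenvalues*, Internat. J. Math. 12 (2001), 769–789.

[BB] E. Bedford, D. Burns, *Holomorphic mapping of annuli in $\mathbb C^n$ and the associated extremal function*, Ann. Scuola Norm. Sup. Pisa 6 (1979).

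[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[BM] F. Bogomolov, M. McQuillan, *Rational curves on foliated varieties*, in Foliation Theory in Algebraic Geometry, Springer, 2016.

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[Do] S. Donaldson, *Holomorphic discs and the complex Monge–Ampère equation*, J. Symplectic Geom. 1 (2002).

[DP] A. Derdzinski, J. Park, *Almost-product Kähler surfaces*, arXiv:2608.17710.

[DPa] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).

[Fl] H. Flenner, *Restrictions of semistable bundles on projective varieties*, Comment. Math. Helv. 59 (1984).

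[Fu] T. Fujita, *On Kähler fiber spaces over curves*, J. Math. Soc. Japan 30 (1978).

[Go] S. I. Goldberg, *Integrability of almost Kaehler manifolds*, Proc. Amer. Math. Soc. 21 (1969).

[Gr] P. Griffiths, *Periods of integrals on algebraic manifolds, III*, Publ. Math. IHÉS 38 (1970).

[Gu] H. Guenancia, *Semistability of the tangent sheaf of singular varieties*, Algebr. Geom. 3 (2016).

[MN] T. Murphy, P.-A. Nagy, *Complex Riemannian foliations of open Kähler manifolds*, arXiv:1512.04390.

[N1] P.-A. Nagy, *Nearly Kähler geometry and Riemannian foliations*, Asian J. Math. 6 (2002).

[N2] P.-A. Nagy, *Rigidity of Riemannian foliations with complex leaves on Kähler manifolds*, J. Geom. Anal. 13 (2003); arXiv:math/0204046.

[Se] K. Sekigawa, *On some compact Einstein almost Kähler manifolds*, J. Math. Soc. Japan 39 (1987).

[Sm] S. Semmes, *Complex Monge–Ampère and symplectic manifolds*, Amer. J. Math. 114 (1992).
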